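\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\Prob}[1]{\mathbb{P}\left\{#1\right\}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Cr}{\mathcal{C}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\lfree}{\lambda_{\mathrm{free}}}
\newcommand{\Xfree}{X_{\mathrm{free}}}

\begin{document}

\title[Alignment and Extreme Eigenvalues]{On Matrix Alignment and the Extreme Eigenvalues of a Gaussian Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tropp's alignment parameter $w$ measures how nearly the coefficients of a Gaussian matrix series commute. We show that this parameter alone decides how far the extreme eigenvalues can stray from the predictions of free probability. For every $d\times d$ Hermitian Gaussian matrix, the expected largest eigenvalue exceeds the edge of the free model by at most $w\sqrt{2\log d}$, and the constant is optimal. A reverse bound holds with no dependence on the dimension. In particular, the second-order matrix Khintchine inequality is valid with no logarithm on its variance term. The proof combines Lehner's formula with Gaussian integration by parts.
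\end{abstract}

\maketitle

\section{Introduction}

The matrix Khintchine inequality determines the norm of a Gaussian matrix up to a factor $\sqrt{\log d}$. This factor is present for a diagonal matrix and absent for a Wigner matrix. Tropp \cite{Tro18} proposed to separate the two cases with an \emph{alignment parameter}, which is small when the coefficients of the matrix are far from commuting. For general matrices, he reduced the logarithm on the variance term to $(\log d)^{1/4}$. He removed it only under a strong symmetry assumption, and then at the price of a suboptimal error term. Later work on intrinsic freeness \cite{BBvH23} removed the logarithm in general, but with a different parameter, and there are matrices for which that parameter is large while the alignment is small.

Two questions remained. Does small alignment suffice by itself? If so, how small must it be? This paper answers both, with sharp constants in the upper bounds.

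\subsection{Gaussian Series}

Fix Hermitian $d\times d$ matrices $A_0,A_1,\dots,A_n$ with $d\ge2$, and let $g_1,\dots,g_n$ be independent standard normal variables. Every Hermitian matrix with jointly Gaussian entries has the form
\[
X=A_0+\sum\nolimits_{i=1}^n g_iA_i .
\]
We call $X$ \emph{centered} when $A_0=0$. Define
\[
\Phi(M)=\sum\nolimits_{i=1}^n A_iMA_i
\qquad\text{and}\qquad
\sigma=\norm{\Phi(I)}^{1/2},
\]
and assume that $\sigma>0$. The map $\Phi$ preserves the semidefinite order $\preceq$.

The symbol $\norm{\cdot}$ denotes the spectral norm, $\norm{\cdot}_{\mathrm F}$ the Frobenius norm, and $|\cdot|$ the norm of a vector. The trace is not normalized, and inner products are conjugate linear in the first argument. The letter $\mathrm C$ stands for a universal constant that need not be the same from line to line.

\subsection{Alignment and the Free Edge}

For $d\times d$ matrices $U,V,W$, the \emph{crossing sum} is
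\[
\Cr(U,V,W)=\sum\nolimits_{i,j=1}^n A_i\,U\,A_j\,V\,A_i\,W\,A_j .
\]
The \emph{alignment parameter} \cite[Def.~3.1]{Tro18} is
\[
w=\max\bigl\{\norm{\Cr(U,V,W)}^{1/4}: U,V,W\text{ unitary}\bigr\}.
\]
It satisfies $w\le\sigma$, with equality when the coefficients commute. Every contraction is an average of two unitaries, so
\begin{equation}\label{eq:cross}
\norm{\Cr(U,V,W)}\le w^4\norm U\norm V\norm W
\qquad\text{for all }U,V,W .
\end{equation}

The \emph{free model} of $X$ is the operator $\Xfree=A_0\otimes1+\sum_iA_i\otimes s_i$, where $s_1,\dots,s_n$ is a free semicircular family. Write $\lfree$ for the top of its spectrum. Lehner's formula \cite{Leh99} states that
\begin{equation}\label{eq:lehner}
\lfree=\inf_{G\succ0}\ \lmax\bigl(A_0+G^{-1}+\Phi(G)\bigr).
\end{equation}
(Apply \cite[Lem.~2.4]{BBvH23} after adding a large multiple of $I$ to $A_0$.) Our proofs use nothing else from free probability, so the reader may take \eqref{eq:lehner} as a definition. The norm $\norm{\Xfree}$ is the larger of the values of $\lfree$ for $X$ and for $-X$. The choice $G=I/\sigma$ shows that $\norm{\Xfree}\le2\sigma$ in the centered case.

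\subsection{Summary of Results}

We prove that every Gaussian series obeys
\[
\lfree-8w\sqrt{\log(\e\sigma/w)}\ \le\ \E\lmax(X)\ \le\ \lfree+w\sqrt{2\log d}.
\]
We also show that the upper tail of a centered series is controlled by the large deviation rate of a GUE matrix of order $(\sigma/w)^2$. Full statements appear in Sections~\ref{sec:new} and~\ref{sec:gue}.

\subsection{Outline}

Section~\ref{sec:history} reviews earlier bounds and states the new ones, which are proved in Section~\ref{sec:proofs}. The examples in Section~\ref{sec:examples} establish sharpness and separate the alignment from the parameter of \cite{BBvH23}. Section~\ref{sec:future} lists questions that we leave open. Appendix~\ref{app:interp} proves an interpolation inequality that we need.

\section{History and Results}\label{sec:history}

Earlier estimates are most easily sorted by the information that they require about the coefficients.

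\subsection{Bounds that use the variance}

The basic result of matrix concentration needs only the parameter $\sigma$.

\begin{thm}[Oliveira \cite{Oli10}; Tropp \cite{Tro12}]\label{thm:classic}
For each $\beta\ge0$,
\[
\E\tr\e^{\beta X}\le d\,\exp\bigl\{\beta\lmax(A_0)+\beta^2\sigma^2/2\bigr\}.
\]
\end{thm}

For a centered series, it follows that $\E\lmax(X)\le\sigma\sqrt{2\log d}$. This is asymptotically exact for a diagonal matrix with independent standard normal entries. The Gaussian unitary ensemble (GUE) behaves quite differently. We always normalize it so that $\E X^2=I$.

\begin{thm}[Haagerup--Thorbj{\o}rnsen \cite{HT03}]\label{thm:ht}
If $X$ is a GUE matrix of order $d$, then for each $\beta\ge0$,
\[
\E\tr\e^{\beta X}\le d\,\exp\bigl\{2\beta+\beta^2/(2d)\bigr\}.
\]
\end{thm}

Here the linear term is the edge of the semicircle law, and the quadratic term is small. The proof rests on an exact formula that is special to the GUE.

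\subsection{Bounds that use the alignment}

The diagonal matrix has $w=1$, while the GUE has $w=d^{-1/2}$. The following \emph{second-order Khintchine inequality} turns this distinction into an estimate.

\begin{thm}[Tropp \protect{\cite[Cor.~3.6]{Tro18}}]\label{thm:tropp}
If $X$ is centered and $d\ge8$, then
\[
\E\norm X\le3\sigma\,(2\e\log d)^{1/4}+w\,(2\e\log d)^{1/2}.
\]
\end{thm}

The first term grows with the dimension, however small $w$ may be. The same paper treats \emph{strongly isotropic} series, for which every matrix $\E X^p$ is a multiple of the identity. For these, it gives $\E\norm X\lessapprox2\sigma$ as soon as $w(\log d)^{5/4}\ll\sigma$. Tropp points out that the exponent $5/4$ is too large and that the diagonal matrix calls for $1/2$.

\subsection{Bounds that use the covariance}

Bandeira, Boedihardjo and van Handel introduced the parameter
\[
v^2=\max\nolimits_{\norm M_{\mathrm F}=1}\ \sum\nolimits_{i=1}^n|\tr(A_iM)|^2,
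\]
which is the norm of the covariance matrix of the entries of $X$. They proved the upper half of the next theorem. The lower half is due to Bandeira, Cipolloni, Schr\"oder and van Handel.

\begin{thm}[\cite{BBvH23,BCSvH24}]\label{thm:bbvh}
Every Gaussian series satisfies
\[
\bigl|\,\E\norm X-\norm{\Xfree}\,\bigr|\le\mathrm C\sqrt{\sigma v}\,(\log d)^{3/4}.
\]
\end{thm}

Crossing sums enter the proof, but not through $w$. The argument requires the supremum of the alignment parameters of a sequence of larger auxiliary matrices, and this supremum is then bounded by $\sqrt{\sigma v}$. In particular, $w\le\sqrt{\sigma v}$. See \cite[Sec.~1.4]{BBvH23} and \cite[Rem.~4.8]{vH25} for accounts of why the direct use of $w$ fell short.

The parameter $v$ is much easier to compute than $w$, but it is small only when $X$ contains many independent variables. Indeed, if $\Phi(I)=\sigma^2I$, then
\[
v^2\ge\max\nolimits_{i\ge1}\norm{A_i}_{\mathrm F}^2\ge\sigma^2d/n .
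\]
For such a series with $n\le d$ terms, no bound in terms of $v$ detects any freeness, whatever the power of the logarithm. Section~\ref{sec:short} shows that $w$ can be small as soon as $n\gg\sqrt d$.

Several recent papers are close to ours in method. Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKN26} approach matrix concentration through operators on Fock spaces. The operators $\delta$ and $\partial_i$ that we use below are the creation and annihilation operators of Gaussian Fock space, and we claim no credit for this viewpoint or for any bound in terms of $v$. Collins and Yamagishi \cite{CY26} prove edge bounds of Lehner type for sums of GUE matrices with matrix coefficients. Bahmani \cite{Bah26} studies Gaussian series through differential inequalities for the quenched free entropy. Among general bounds that involve only $\sigma$, $w$ and $d$, we know of none that improves on Theorem~\ref{thm:tropp}.

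\subsection{The free edge, up to the alignment}\label{sec:new}

Our main result requires no symmetry and allows an arbitrary mean.

\begin{thm}\label{thm:main}
For every Gaussian series and each $\beta\ge0$,
\begin{equation}\label{eq:mgf}
\E\tr\e^{\beta X}\le d\,\exp\bigl\{\beta\lfree+\beta^2w^2/2\bigr\}.
\end{equation}
Consequently, $\Prob{\lmax(X)\ge\lfree+t}\le d\,\e^{-t^2/2w^2}$ for $t\ge0$, and
\[
\E\lmax(X)\le\lfree+w\sqrt{2\log d},
\qquad
\E\norm X\le\norm{\Xfree}+w\sqrt{2\log(2d)} .
\]
\end{thm}

For a centered series, we obtain
\[
\E\norm X\le2\sigma+w\sqrt{2\log(2d)} .
\]
Thus the factor $(\log d)^{1/4}$ can be deleted from Theorem~\ref{thm:tropp}, strong isotropy is unnecessary, and the exponent $5/4$ drops to $1/2$. The inequality \eqref{eq:mgf} has the same form as Theorem~\ref{thm:classic}, with $w$ in place of $\sigma$. For the GUE it reduces exactly to Theorem~\ref{thm:ht}. The factor $\sqrt2$ in the bound on $\E\lmax(X)$ cannot be lowered, even for series where $w/\sigma$ is arbitrarily small; see Section~\ref{sec:blocks}.

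The reverse inequality does not involve the dimension at all.

\begin{thm}\label{thm:lower}
For every Gaussian series,
\[
\E\lmax(X)\ge\lfree-8w\sqrt{\log(\e\sigma/w)} .
\]
The same bound holds with $\E\norm X$ and $\norm{\Xfree}$ in place of $\E\lmax(X)$ and $\lfree$.
\end{thm}

Together, the two theorems give
\[
\E\norm X=\norm{\Xfree}+o(\sigma)
\qquad\text{whenever}\qquad
w\sqrt{\log d}=o(\sigma).
\]
The conclusion can fail when $w\sqrt{\log d}$ is a constant multiple of $\sigma$, so this threshold is the correct one.

\subsection{Comparison with the GUE}\label{sec:gue}

A subgaussian tail misses the scale of the fluctuations at a soft edge. For centered series, our argument gives a finer estimate.

\begin{thm}\label{thm:gue}
Suppose that $X$ is centered. For each $x\ge2\sigma$,
\begin{equation}\label{eq:ldp}
\Prob{\lmax(X)\ge x}\le d\,\exp\left\{-\frac1{w^2}\int_{2\sigma}^x\sqrt{y^2-4\sigma^2}\,\mathrm dy\right\}.
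\end{equation}
Moreover, $\E\lmax(X)\le2\sigma+w^{4/3}\sigma^{-1/3}(\log d)^{2/3}$.
\end{thm}

Take $\sigma=1$ and $w^2=1/N$. Then the exponent in \eqref{eq:ldp} is exactly the large deviation exponent for the largest eigenvalue of a GUE matrix of order $N$ \cite[Thm.~2.6.6]{AGZ10}. Hence the rate cannot be improved at any $x>2\sigma$. At $x=2+t$, the bound is at most $d\exp\{-\frac43Nt^{3/2}\}$, which has the exponent and the constant of the Tracy--Widom upper tail.

\section{Extreme eigenvalues of a Gaussian series}\label{sec:proofs}

We begin with some elementary facts and a trace inequality for crossing sums. These lead to a differential inequality for $\E\tr\e^{\beta X}$, from which Theorems~\ref{thm:main} and~\ref{thm:gue} follow by two choices of one matrix. The proof of Theorem~\ref{thm:lower} comes last.

\subsection{Preliminaries}

As a function of $g=(g_1,\dots,g_n)$, the eigenvalue $\lmax(X)$ is Lipschitz with constant
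\[
s=\max\left\{\norm{\sum\nolimits_ic_iA_i}:c\in\mathbb R^n,\ |c|=1\right\}.
\]

\begin{lemma}[Parameters]\label{lem:param}
We have $0<s\le w\le\sigma$.
\end{lemma}

\begin{proof}
Since $\sigma>0$, some coefficient is nonzero, so $s>0$. The coefficients are Hermitian, so there is a unit vector $x$ with $s^2=\sum_i\ip x{A_ix}^2$. For $P=xx^*$, we find that $\ip x{\Cr(P,P,P)x}=s^4$. Then \eqref{eq:cross} gives $s\le w$.

For unit vectors $x,y$ and unitary $U,V,W$, write
\begin{equation}\label{eq:pairing}
\ip x{\Cr(U,V,W)y}=\sum\nolimits_{i,j}\ip{A_jU^*A_ix}{VA_iWA_jy}.
\end{equation}
Both $\sum_{i,j}|A_jU^*A_ix|^2$ and $\sum_{i,j}|A_iWA_jy|^2$ are at most $\sigma^4$. The Cauchy--Schwarz inequality yields $w\le\sigma$.
\end{proof}

Next, let $u_1,\dots,u_n$ and $f$ be functions of $g$ with values in a finite-dimensional Hilbert space. The \emph{divergence} of the family $u$ is
\[
\delta(u)=\sum\nolimits_i(g_iu_i-\partial_iu_i).
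\]
Gaussian integration by parts says that
\begin{equation}\label{eq:ibp}
\E\ip f{\delta(u)}=\sum\nolimits_i\E\ip{\partial_if}{u_i}.
\end{equation}
This holds when the functions are locally Lipschitz and grow at most exponentially, along with their first derivatives. In particular, $\E\delta(u)=0$. The following identity is standard \cite[Sec.~1.3]{Nua06}.

\begin{lemma}[Second moment of a divergence]\label{lem:div}
Suppose that each $u_i$ is smooth and that it and its derivatives grow at most exponentially. Then
\[
\E|\delta(u)|^2=\sum\nolimits_i\E|u_i|^2+\sum\nolimits_{i,j}\E\ip{\partial_ju_i}{\partial_iu_j}.
\]
\end{lemma}

\begin{proof}
Differentiation gives $\partial_j\delta(u)=u_j+\delta(\partial_ju)$. By \eqref{eq:ibp},
\[
\E|\delta(u)|^2=\sum\nolimits_j\E\ip{u_j+\delta(\partial_ju)}{u_j}.
\]
Apply \eqref{eq:ibp} once more to the terms that contain a divergence.
\end{proof}

\subsection{Crossings}

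The bound \eqref{eq:cross} has a H\"older form, in which the weight of an exponential may be spread over several positions. The use of complex interpolation for this purpose is due to Tropp \cite{Tro18}; see also \cite[Sec.~4]{BBvH23}. Appendix~\ref{app:interp} proves the case that we need.

\begin{prop}\label{prop:holder}
Let $H$ be Hermitian, let $V$ be arbitrary, and let $a,b,c\ge0$. Then
\[
\left|\tr\bigl[\Cr(\e^{aH},V,\e^{bH})\,\e^{cH}\bigr]\right|\le w^4\norm V\,\tr\e^{(a+b+c)H}.
\]
\end{prop}

\subsection{A differential inequality}

Write $\Psi(\beta)=\E\tr\e^{\beta X}$. The next estimate is the core of the paper.

\begin{prop}\label{prop:ode}
For each $\beta>0$ and each positive-definite matrix $G$,
\[
\frac{\Psi'(\beta)}{\Psi(\beta)}\le\lmax\bigl(A_0+G^{-1}+\Phi(G)\bigr)+\frac{\beta^2w^4}4\norm G .
\]
\end{prop}

We complete a square, as one does to prove the upper bound in Lehner's formula. For Gaussian variables, this step leaves one extra term. Because the square is taken against a function of $X$ itself, that term is a crossing sum with the original coefficients.

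\begin{proof}
Equip the space of matrices with the inner product $\ip MN=\tr(M^*N)$. Define
\[
\psi=\e^{\beta X/2}
\qquad\text{and}\qquad
u_i=G^{1/2}A_i\psi .
\]
These functions meet the conditions of Lemma~\ref{lem:div}. We have $\Psi(\beta)=\E\ip\psi\psi$ and $\Psi'(\beta)=\E\ip\psi{X\psi}$. Integrating by parts twice, we obtain
\begin{align*}
\E\ip\psi{(X-A_0)\psi}
&=\sum\nolimits_i\E\,\partial_i\ip\psi{A_i\psi}
=2\re\sum\nolimits_i\E\ip{\partial_i\psi}{A_i\psi}\\
&=2\re\E\ip{G^{-1/2}\psi}{\delta(u)}\\
&\le\E\ip\psi{G^{-1}\psi}+\E\norm{\delta(u)}_{\mathrm F}^2 .
\end{align*}
The matrices $\partial_i\psi$ are Hermitian, so Lemma~\ref{lem:div} gives
\[
\E\norm{\delta(u)}_{\mathrm F}^2=\E\ip\psi{\Phi(G)\psi}+\E\Delta,
\qquad\text{where}\quad
\Delta=\sum\nolimits_{i,j}\tr\bigl[(\partial_j\psi)A_iGA_j(\partial_i\psi)\bigr].
\]
Therefore,
\begin{equation}\label{eq:square}
\Psi'(\beta)\le\lmax\bigl(A_0+G^{-1}+\Phi(G)\bigr)\,\Psi(\beta)+\E\Delta .
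\end{equation}

It remains to bound $\Delta$. Use Duhamel's formula in the two forms
\[
\partial_j\psi=\int_0^{\beta/2}\e^{(\beta/2-a)X}A_j\,\e^{aX}\,\mathrm da,
\qquad
\partial_i\psi=\int_0^{\beta/2}\e^{bX}A_i\,\e^{(\beta/2-b)X}\,\mathrm db .
\]
After substitution, the coefficients appear in the order $j,i,j,i$. Cycle the trace to reach
\[
\Delta=\int_0^{\beta/2}\!\!\int_0^{\beta/2}\tr\bigl[\Cr(\e^{aX},G,\e^{bX})\,\e^{(\beta-a-b)X}\bigr]\,\mathrm da\,\mathrm db .
\]
Proposition~\ref{prop:holder} applies to each realization of $X$, so
\[
|\Delta|\le(\beta/2)^2\,w^4\norm G\,\tr\e^{\beta X}.
\]
Take the expectation and insert the result in \eqref{eq:square}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

A matrix that nearly attains the infimum in \eqref{eq:lehner} may have a large norm, so we regularize it. Given $G\succ0$ and $t>0$, put $G_t=(G^{-1}+tI)^{-1}$. Then $G_t\preceq G$ and $\norm{G_t}\le1/t$. Since $\Phi$ preserves order,
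\[
A_0+G_t^{-1}+\Phi(G_t)\preceq A_0+G^{-1}+\Phi(G)+tI .
\]
Apply Proposition~\ref{prop:ode} to $G_t$, and take the infimum over $G$. The choice $t=\beta w^2/2$ gives
\[
\frac{\Psi'(\beta)}{\Psi(\beta)}\le\lfree+t+\frac{\beta^2w^4}{4t}=\lfree+\beta w^2 .
\]
Integrate from $\Psi(0)=d$ to obtain \eqref{eq:mgf}.

Now use $\e^{\beta\lmax(X)}\le\tr\e^{\beta X}$. Markov's inequality with $\beta=t/w^2$ proves the tail bound. Jensen's inequality gives
\[
\E\lmax(X)\le\lfree+\frac{\beta w^2}2+\frac{\log d}\beta ,
\]
and we select $\beta=\sqrt{2\log d}/w$. For the norm, note that $-X$ has the same alignment as $X$ and that $\e^{\beta\norm X}\le\tr\e^{\beta X}+\tr\e^{-\beta X}$. The same calculation applies with $2d$ in place of $d$. \qed

\subsection{Proof of Theorem~\ref{thm:gue}}

Apply Proposition~\ref{prop:ode} with $G=\gamma I$, and minimize over $\gamma>0$:
\begin{equation}\label{eq:iso}
\frac{\Psi'(\beta)}{\Psi(\beta)}\le\min_{\gamma>0}\left[\frac1\gamma+\gamma\left(\sigma^2+\frac{\beta^2w^4}4\right)\right]=\sqrt{4\sigma^2+\beta^2w^4}=:h(\beta).
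\end{equation}
The function $h$ increases from $h(0)=2\sigma$, and its inverse is $h^{-1}(y)=w^{-2}\sqrt{y^2-4\sigma^2}$. Markov's inequality with $\beta=h^{-1}(x)$ yields
\[
\Prob{\lmax(X)\ge x}\le d\exp\left\{-\beta x+\int_0^\beta h(b)\,\mathrm db\right\}
=d\exp\left\{-\int_{2\sigma}^xh^{-1}(y)\,\mathrm dy\right\}.
\]
This is \eqref{eq:ldp}.

For the expectation, observe that $h(\beta)\le2\sigma+\beta^2w^4/(4\sigma)$. Integrate \eqref{eq:iso} and apply Jensen's inequality to get
\[
\E\lmax(X)\le2\sigma+\frac{\beta^2w^4}{12\sigma}+\frac{\log d}\beta .
\]
Choose $\beta^3=6\sigma w^{-4}\log d$. The last two terms then add up to $\frac32\,6^{-1/3}\,w^{4/3}\sigma^{-1/3}(\log d)^{2/3}$, and the numerical factor is less than one. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

We need a good trial matrix for \eqref{eq:lehner}. Following Haagerup and Thorbj{\o}rnsen \cite{HT05}, we use an expected resolvent. The spectral parameter will be real and slightly random, so that it always stays to the right of the spectrum.

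\smallskip\noindent\emph{Step 1: The trial matrix.}
Set
\[
m=\E\lmax(X),\qquad L=\log(\e\sigma/w)\ge1,\qquad t=w\sqrt{8L},
\]
and define
\[
z=\max\{m+2t,\ \lmax(X)+t\},\qquad H=zI-X,\qquad R=H^{-1},\qquad G=\E R .
\]
Then $0\prec R\preceq I/t$ and $G\succ0$. Let $\Omega$ be the event that $\lmax(X)>m+t$. Gaussian concentration and the Gaussian Poincar\'e inequality \cite[Thms.~5.6 and~3.20]{BLM13}, together with $s\le w$, give
\begin{equation}\label{eq:rare}
\mathbb P(\Omega)\le\e^{-t^2/2w^2}=\left(\frac w{\e\sigma}\right)^4
\qquad\text{and}\qquad
\E z\le m+2t+w .
\end{equation}
The function $z$ is $s$-Lipschitz and is constant off $\Omega$. Hence the matrix $B=\sum_i(\partial_iz)A_i$ satisfies $\norm B\le w^2\,\mathbf 1_\Omega$ almost everywhere. We also record that
\begin{equation}\label{eq:dR}
\partial_iR=RA_iR-(\partial_iz)R^2 .
\end{equation}

\smallskip\noindent\emph{Step 2: A test vector.}
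Fix a unit vector $\xi$. Put $u_i=RA_i\xi$ and $\varphi=\delta(u)$. By \eqref{eq:dR},
\begin{equation}\label{eq:phi}
H\varphi=\zeta+r,
\qquad\text{where}\quad
\zeta=(X-A_0-\Phi(R))\xi
\quad\text{and}\quad
r=RB\xi .
\end{equation}
Let $\eta=G^{-1}\xi$. Since $H\succ0$ and $\E\varphi=0$,
\[
0\le\E\ip{\xi+\varphi-R\eta}{H(\xi+\varphi-R\eta)}
=\E\ip{\xi+\varphi}{H(\xi+\varphi)}-\ip\xi{G^{-1}\xi}.
\]
In other words,
\begin{equation}\label{eq:schur}
\ip\xi{G^{-1}\xi}\le\E\ip\xi{H\xi}+2\re\E\ip\xi{H\varphi}+\E\ip{H\varphi}\varphi .
\end{equation}

\smallskip\noindent\emph{Step 3: The three terms.}
The definition of $H$ and the identity \eqref{eq:phi} show that
\[
\E\ip\xi{H\xi}=\E z-\ip\xi{A_0\xi},
\qquad
\E\ip\xi{H\varphi}=-\ip\xi{\Phi(G)\xi}+\E\ip\xi r .
\]
For the third term, \eqref{eq:dR} gives
\[
\partial_i\zeta=A_i\xi-\Phi(RA_iR)\xi+(\partial_iz)\Phi(R^2)\xi .
\]
Apply \eqref{eq:ibp} with $f=\zeta$ to see that
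\begin{align*}
\E\ip{H\varphi}\varphi
&=\sum\nolimits_i\E\ip{\partial_i\zeta}{RA_i\xi}+\E\ip r\varphi\\
&=\ip\xi{\Phi(G)\xi}-\E\ip\xi{\Cr(R,R,R)\xi}+\E\ip{\Phi(R^2)\xi}r+\E\ip r\varphi .
\end{align*}
Substitute these expressions into \eqref{eq:schur}, and bound the crossing sum with \eqref{eq:cross}:
\begin{equation}\label{eq:super}
\ip\xi{(A_0+G^{-1}+\Phi(G))\xi}\le\E z+\frac{w^4}{t^3}+\E\Bigl[\,|r|\,\bigl(2+\norm{\Phi(R^2)}+|\varphi|\bigr)\Bigr].
\end{equation}

\smallskip\noindent\emph{Step 4: The remainder.}
Recall that $w\le t$ and $w\le\sigma$. We have $|r|\le w\,\mathbf 1_\Omega$ and $\norm{\Phi(R^2)}\le\sigma^2/w^2$. From \eqref{eq:phi},
\[
(\E|\varphi|^2)^{1/2}\le\frac1t\left(\sigma+\frac{\sigma^2}t+w\right)\le\frac{3\sigma^2}{w^2}.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:rare}, the last term in \eqref{eq:super} is at most
\[
w\cdot\left(\frac w{\e\sigma}\right)^2\cdot\frac{6\sigma^2}{w^2}\le0.82\,w .
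\]
Also, $w^4/t^3\le0.05\,w$. The matrix $G$ does not depend on $\xi$, so \eqref{eq:lehner}, \eqref{eq:rare} and \eqref{eq:super} combine to give
\[
\lfree\le m+2t+1.87\,w\le m+8w\sqrt L .
\]
The statement about norms follows when we apply this bound to both $X$ and $-X$. \qed

\section{Examples}\label{sec:examples}

\subsection{Direct sums of GUE matrices}\label{sec:blocks}

Let $X$ be the direct sum of $d/N$ independent GUE matrices of order $N$. Then $\sigma=1$ and $\lfree=2$. We claim that $w=N^{-1/2}$.

The coefficients of a single block satisfy $\sum_iA_i\otimes A_i=N^{-1}\sum_{a,b}E_{ab}\otimes E_{ba}$, where the $E_{ab}$ are matrix units. Multiplying out, we find that the $(k,l)$ block of $\Cr(U,V,W)$ equals $N^{-2}W_{kl}V_{lk}U_{kl}$. For unitary $U,V,W$ and unit vectors $x,y$, it follows that
\[
N^2\,|\ip x{\Cr(U,V,W)y}|\le\sum\nolimits_{k,l}|W_{kl}^*x_k|\,|U_{kl}y_l|\le1 ,
\]
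by the Cauchy--Schwarz inequality. The identity matrices attain this bound, which proves the claim.

The diagonal of $X$ consists of $d$ independent centered normal variables with variance $w^2$. Therefore
\[
\E\lmax(X)\ge(1-o(1))\,w\sqrt{2\log d}
\qquad\text{as }d\to\infty .
\]
Keeping $N$ fixed, we see that the factor $\sqrt2$ in Theorem~\ref{thm:main} is optimal. If instead $N\to\infty$ and $\log d\sim8N$, then $w\sqrt{\log d}$ remains bounded while $\E\lmax(X)\ge4-o(1)$. So the threshold in Section~\ref{sec:new} is also optimal.

\subsection{Short series}\label{sec:short}

We now exhibit coefficients with small $w$ and large $v$. They are drawn at random and then held fixed.

\begin{prop}\label{prop:short}
Suppose that $\sqrt d\le n\le d$, and let $\sqrt nA_1,\dots,\sqrt nA_n$ be independent GUE matrices of order $d$. With probability tending to one as $d\to\infty$,
\[
\frac12\le\sigma^2\le\mathrm C,\qquad v^2\ge\frac d{2n},\qquad w^4\le\frac{\mathrm C\sqrt d}n .
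\]
\end{prop}

For instance, $n=\lceil d^{2/3}\rceil$ gives $w\le\mathrm Cd^{-1/24}$, while $v$ is at least of order $d^{1/6}$. Theorems~\ref{thm:main} and~\ref{thm:lower} then show that $\E\lmax(X)=\lfree+o(1)$, uniformly over all means $A_0$. The error term in Theorem~\ref{thm:bbvh} diverges for these series.

\begin{proof}
The variable $nd\tr A_i^2$ is chi-square with $d^2$ degrees of freedom. So, with high probability, $\tr A_i^2\ge d/(2n)$ for every $i$. This gives the lower bounds on $\sigma$ and $v$.

For each real unit vector $c$, the matrix $\sqrt n\sum_ic_iA_i$ is a GUE matrix. Theorem~\ref{thm:ht} and a net of at most $5^n$ points show that, with high probability,
\begin{equation}\label{eq:flat}
\norm{\sum\nolimits_ic_iA_i}\le\mathrm C|c|/\sqrt n
\qquad\text{for all }c\in\mathbb C^n .
\end{equation}
In particular, $\sigma^2\le\mathrm C$.

For $d\times n$ matrices $P,Q$ with columns $p_i,q_j$ and a $d\times d$ matrix $V$, define
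\[
F(P,V,Q)=\sum\nolimits_{i,j}\ip{A_jp_i}{VA_iq_j}.
\]
The right-hand side of \eqref{eq:pairing} has this form, with $p_i=U^*A_ix$ and $q_j=WA_jy$. By \eqref{eq:flat}, the corresponding matrices $P$ and $Q$ have norm at most $\mathrm C/\sqrt n$. Hence
\begin{equation}\label{eq:wF}
w^4\le\frac{\mathrm C}n\,\sup\bigl\{|F(P,V,Q)|:\norm P,\norm V,\norm Q\le1\bigr\}.
\end{equation}

Fix three contractions $P,V,Q$. Since $\E[A_iVA_i]=(nd)^{-1}(\tr V)I$, we have $|\E F|\le1$. Write $A_j=(nd)^{-1/2}\sum_kh_{jk}E_k$, where the $E_k$ form an orthonormal basis of Hermitian matrices and $h$ is a standard normal vector. The linear map $h\mapsto(A_jp_i)_{i,j}\in\mathbb C^{dn^2}$ has norm at most $(nd)^{-1/2}$, and the same is true for $Q$. Thus $F$ is a quadratic form in $h$ whose matrix $M$ has rank at most $dn^2$ and satisfies
\[
\norm M\le(nd)^{-1},\qquad\norm M_{\mathrm F}\le d^{-1/2}.
\]
Apply the Hanson--Wright inequality \cite{RV13} to the real and imaginary parts. For $\tau>0$, except with probability $4\e^{-\tau}$,
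\[
|F-\E F|\le\mathrm C\bigl(\norm M_{\mathrm F}\sqrt\tau+\norm M\tau\bigr).
\]
With $\tau=20d^2$, this gives $|F|\le\mathrm C(\sqrt d+d/n)\le\mathrm C\sqrt d$.

Finally, choose a $1/6$-net in each of the three unit balls. Their real dimensions add up to at most $6d^2$, so there are at most $13^{6d^2}\le\e^{16d^2}$ triples. The function $F$ is real linear in each argument, so its supremum is at most twice its maximum over the nets. A union bound and \eqref{eq:wF} finish the proof.
\end{proof}

\section{Further Research Directions}\label{sec:future}

We close with four questions that our argument does not settle.

\begin{enumerate}
\item Our results concern the outer edges of the spectrum. Does the whole spectrum of $X$ lie within $\mathrm Cw\sqrt{\log d}$ of the spectrum of $\Xfree$ with high probability? In an interior gap, the natural choice of $G$ is indefinite, and the square in Proposition~\ref{prop:ode} no longer has a sign.

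\item The factor $\sqrt{\log(\e\sigma/w)}$ in Theorem~\ref{thm:lower} comes only from the event $\Omega$. We do not know whether $\E\lmax(X)\ge\lfree-\mathrm Cw$ holds in general.

\item The alignment remains hard to compute. It would be useful to have a tractable upper bound that is small for the series in Proposition~\ref{prop:short}.

\item For a series with random signs, the derivatives in Proposition~\ref{prop:ode} become differences, and the extra term is no longer an exact crossing sum. Does \eqref{eq:mgf} still hold with the same constants?
\end{enumerate}

\appendix

\section{Interpolation of Crossing Sums}\label{app:interp}

\begin{proof}[Proof of Proposition~\ref{prop:holder}]
Consider the multilinear form
\[
T(Y_1,Y_2,Y_3,Y_4)=\tr\bigl[\Cr(Y_1,Y_2,Y_3)Y_4\bigr]=\sum\nolimits_{i,j}\tr\bigl[A_iY_1A_jY_2A_iY_3A_jY_4\bigr].
\]
A cyclic shift of the arguments only exchanges the names of $i$ and $j$, so it leaves $T$ unchanged. Together with \eqref{eq:cross}, this shows that
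\begin{equation}\label{eq:corner}
|T(Y_1,Y_2,Y_3,Y_4)|\le w^4\norm{Y_k}_1\prod\nolimits_{l\ne k}\norm{Y_l}
\qquad\text{for }k=1,2,3,4,
\end{equation}
where $\norm{\cdot}_1$ is the trace norm.

Put $\beta=a+b+c$. For $(z_1,z_2)\in\mathbb C^2$, define
\[
f(z_1,z_2)=T\bigl(\e^{z_1H},\,V,\,\e^{z_2H},\,\e^{(\beta-z_1-z_2)H}\bigr).
\]
The function $f$ is a finite sum of exponentials with real frequencies. It is entire, and it is bounded whenever the real parts of its arguments are bounded. For $p\in\mathbb R^2$, let
\[
\mu(p)=\sup\nolimits_{y\in\mathbb R^2}|f(p+\mathrm iy)| .
\]
Given $p,q,y\in\mathbb R^2$, apply the three lines theorem to $\omega\mapsto f((1-\omega)p+\omega q+\mathrm iy)$ on the strip $0\le\re\omega\le1$. We obtain
\[
\mu\bigl((1-\theta)p+\theta q\bigr)\le\mu(p)^{1-\theta}\mu(q)^\theta
\qquad\text{for }0\le\theta\le1 .
\]
So the maximum of $\mu$ over the triangle with vertices $(0,0)$, $(\beta,0)$ and $(0,\beta)$ occurs at a vertex. At each vertex, one of the three exponentials has trace norm $\tr\e^{\beta H}$ and the other two are unitary. By \eqref{eq:corner}, $\mu\le w^4\norm V\tr\e^{\beta H}$ at the vertices. The point $(a,b)$ lies in the triangle, so the same bound holds for $|f(a,b)|$.
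\end{proof}

\end{document}
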